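\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\setlist[enumerate]{label=$(\arabic*)$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^m}
\newcommand{\va}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\wc}{\rightharpoonup}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Regularity at the second critical exponent]{Optimal partial regularity and the structure of defect measures at the second critical exponent}
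\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study stationary solutions of
$$
-\Delta u=|u|^{p-1}u,\qquad p=\frac{n+1}{n-3},\quad n\geq 7.
$$
This is the smallest supercritical exponent at which energy can concentrate, and the known theory allows singular sets of dimension one. We prove that the singular set of every stationary solution, and of every weak limit of such solutions, is countable. For nonnegative solutions we determine the local structure completely. The weak limit is smooth outside a discrete set, the defect measure is a locally finite network of straight segments with integer multiplicities, and blow-up limits are unique. In particular, a nonnegative stationary solution has only isolated singularities, is asymptotic to the radial singular solution at each of them, and has the optimal weak $L^q$ regularity. The main tool is a one-sided {\L}ojasiewicz inequality near sums of bubbles, whose sign is opposite to that of the monotonicity formula.
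\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Problem setting and main results}
Let $\Omega\subset\R^n$ be open and $p>\frac{n+2}{n-2}$. We are concerned with the singularities of solutions of
\begin{equation}\label{eq}
-\Delta u=f(u):=|u|^{p-1}u\quad\text{in }\Omega.
\end{equation}
Write $F(t)=\frac{|t|^{p+1}}{p+1}$ and $e(u)=\frac12|\na u|^2-F(u)$.

\begin{defn}[Stationary solutions]
A distributional solution $u\in(H^1_{\loc}\cap L^{p+1}_{\loc})(\Omega)$ of \eqref{eq} is stationary if
\begin{equation}\label{sta}
\int\big(e(u)\dv Y-DY(\na u,\na u)\big)=0\quad\text{for all }Y\in C_0^\infty(\Omega,\R^n).
\end{equation}
For any solution, $\sing(u)$ is the set of points near which $u$ is unbounded.
\end{defn}

The regularity theory is governed by $\alpha_p=\frac{2(p+1)}{p-1}$, the dimension in which $p$ is Sobolev critical. Pacard \cite{Pac93,Pac94} proved that $\HH^{n-\alpha_p}(\sing(u))=0$. Following Lin's analysis of harmonic maps \cite{Lin99}, Wang and Wei \cite{WW15} showed that bounded sequences of stationary solutions are strongly compact if $\alpha_p$ is not an integer. If $\alpha_p$ is an integer, energy may be lost along an $(n-\alpha_p)$-rectifiable set. Fu, Wang and Zhang \cite{FWZ24} then applied the methods of Naber and Valtorta \cite{NV17}. For non-integer $\alpha_p$ they proved that $\sing(u)$ is $(n-\lfloor\alpha_p\rfloor-1)$-rectifiable and that
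\begin{equation}\label{weakLq}
D^ju\in L^{q_j,\infty}_{\loc},\qquad q_j=\frac{(p-1)(\lfloor\alpha_p\rfloor+1)}{2+j(p-1)}.
\end{equation}

For integer $\alpha_p$ these methods lose a full dimension. As is pointed out in \cite{FWZ24}, a blow-up at a singular point might converge weakly to zero and leave all its energy on an $(n-\alpha_p)$-plane. The same obstruction underlies the codimension three conjecture for stationary harmonic maps. There it is real: Jiang, Li and Yu \cite{JLY26} have constructed stationary harmonic maps into smooth targets with singular sets of codimension two. As far as we know, the bound $\dim\sing(u)\leq n-\alpha_p$ for \eqref{eq} has not been improved at any integer value of $\alpha_p$.

We remove this loss at the first exponent where it occurs, namely $\alpha_p=n-1$. This is known as the second critical exponent \cite{DMP10}. \emph{From now on,}
\begin{equation}\label{range}
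n\geq7,\quad m=n-1,\quad p=\frac{m+2}{m-2},\quad \beta=\frac{2}{p-1}=\frac{n-3}{2},\quad c_0=\beta(\beta+1).
\end{equation}

\begin{thm}\label{thmA}
Let $u$ be a stationary solution of \eqref{eq}.
\begin{enumerate}
\item The set $\sing(u)$ is at most countable.
\item If $u\geq0$, then $\sing(u)$ is locally finite. At each $x_0\in\sing(u)$ there is $\alpha>0$ such that
$$
u(x_0+x)=c_0^{\beta/2}|x|^{-\beta}\big(1+O(|x|^\alpha)\big)\quad\text{as }x\to0.
$$
\end{enumerate}
\end{thm}

In particular, the tangent function of a nonnegative stationary solution at a singular point is unique and nonzero, and no energy is lost in the blow-up.

\begin{cor}\label{corB}
Every nonnegative stationary solution satisfies \eqref{weakLq} for all $j\geq0$. Here $q_j=n/(\beta+j)$, and the derivatives are taken pointwise outside $\sing(u)$.
\end{cor}

The stationary solution $c_0^{\beta/2}|x|^{-\beta}$ shows that singular points occur and that $q_j$ is optimal.

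Theorem \ref{thmA} is a special case of results on weak limits, which are not assumed to be stationary.

\begin{defn}[Limit pairs]
We call $(u,\nu)$ a limit pair in $\Omega$ if there are stationary solutions $u_i$ such that $u_i\wc u$ in $H^1_{\loc}\cap L^{p+1}_{\loc}$ and $|\na u_i|^2\,dx\wc|\na u|^2\,dx+m\nu$ as Radon measures. The measure $\nu\geq0$ is the defect measure. The pair is nonnegative if the $u_i$ can be chosen nonnegative.
\end{defn}

To describe such pairs, put on the unit sphere $\Sp\subset\R^n$
$$
\|w\|_H^2=\int_{\Sp}(|\na w|^2+c_0w^2),\qquad J(w)=\frac12\|w\|_H^2-\int_{\Sp}F(w).
$$
This is the conformally invariant Yamabe functional. By \cite{Oba71}, its positive critical points are the \emph{bubbles}
$$
U_a(\theta)=c_0^{\beta/2}\Big(\frac{1-|a|^2}{|\theta-a|^2}\Big)^\beta,\qquad a\in\R^n,\ |a|<1.
$$
They all have the same energy $J_0=\frac1m\|U_a\|_H^2$.

\begin{thm}\label{thmC}
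Let $(u,\nu)$ be a nonnegative limit pair in $\Omega$ and let $x_0\in\Omega$. There exist $r,\alpha>0$, a function $U$ which is zero or a bubble, finitely many directions $\theta_k\in\Sp$ (possibly none), and positive integers $N_k$ with the following properties.
\begin{enumerate}
\item The function $u$ is smooth in $B_r(x_0)\setminus\{x_0\}$, and
$$
|x|^\beta u(x_0+x)=U(x/|x|)+O(|x|^\alpha).
$$
If $U=0$, then $u$ is smooth at $x_0$ as well.
\item In $B_r(x_0)$ we have $\nu=J_0\sum_kN_k\,\HH^1\llcorner(x_0+\R_+\theta_k)$.
\item The forces at $x_0$ are balanced:
$$
\frac1m\int_{\Sp}\theta\,(|\na U|^2+c_0U^2)\,d\theta+J_0\sum_kN_k\theta_k=0.
$$
\end{enumerate}
\end{thm}

Thus the rectifiable concentration set of \cite{WW15} is a locally finite union of segments and points. The weak limit is smooth across the segments, away from their vertices. The integral term in (3) has length less than $J_0$, so the network has no free ends. Theorem \ref{thmC} may be compared with the theorem of Allard and Almgren \cite{AA76} on stationary one-dimensional varifolds, and (3) with the balancing condition of \cite{BCL86}.

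\begin{thm}\label{thmD}
For every limit pair $(u,\nu)$, with no sign condition, $\sing(u)$ is at most countable.
\end{thm}

\subsection{Difficulties and approaches}
In the variables $w(s,\theta)=e^{-\beta s}u(x_0+e^{-s}\theta)$ the equation reads $w_{ss}-w_s=J'(w)$. The monotonicity formula says that $E=J(w)-\frac12\|w_s\|_{L^2}^2$ decreases to its limit $\Theta$. If $w$ is bounded, convergence follows from Simon's method \cite{Sim83}, as in the work of Bidaut-V\'eron and V\'eron \cite{BV91}. Here $w$ may carry clusters and towers of bubbles, and it may be singular at a sequence of times tending to infinity.

Positive bubbles attract each other: a sum of $k\geq2$ separated bubbles has energy \emph{below} $kJ_0$, as Bahri and Coron \cite{BC88} observed. On the other hand, $E$ approaches $\Theta\geq kJ_0$ from \emph{above}. We show that these two facts are compatible only if the concentrating part of $w$ does not move at all for large $s$. There are three difficulties.

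First, the equation is not a gradient flow. The negative direction of $J''$ at a bubble of scale $\lambda$ produces oscillations of frequency $1/\lambda$. We construct a multiplier for which these oscillations have the favorable sign (Lemma \ref{mult}).

Second, there are bad times, at which $w(s)$ need not be close to a sum of bubbles. The maximal inequality bounds their measure by $C\iint w_s^2$, which is as large as the main term. A transversal Pohozaev identity, applied at many scales, lets us replace $C$ by an arbitrarily small constant (Proposition \ref{bad}).

Third, the bubble scales could vanish to infinite order, and would then be hidden by the regular part of the solution. We subtract a sequence of regular parts. An iteration of De Giorgi type shows that the remainder vanishes in finite time (\S\ref{secC}).

A {\L}ojasiewicz inequality in the presence of bubbling was proved by Topping \cite{Top04} for maps between two-spheres. Wang and Wei \cite{WW21} used positivity, by a different method, to exclude type II blow-up for the energy critical heat equation in dimensions $n\geq7$. The proof of Theorem \ref{thmD} does not use the classification of bubbles. It applies a Pohozaev identity of the kind used by Passaseo \cite{Pas93} in a thin spindle joining two singular points.

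\subsection{Further discussions and remarks}
The norms in Corollary \ref{corB} cannot be bounded in terms of the energy alone. Indeed, concentrating Aubin--Talenti functions of $m$ variables are smooth solutions with locally bounded energy.

The restriction $n\geq7$ gives $p\leq2$ and makes the Euclidean bubbles square integrable. We do not treat $4\leq n\leq6$, nor the integer exponents with $n-\alpha_p\geq2$. In the latter case energy concentrates on sets of dimension at least two, and the corresponding dimension bound for stationary integral varifolds has only recently been announced \cite{Ope26}.

\subsection{Organization of the paper}
Section \ref{secpre} collects the known results that we use. Section \ref{sectimes} treats good and bad times, and \S\ref{secloj} proves the one-sided inequality. The theorems are proved in \S\ref{secmain}.

\subsection{Notations and conventions}
\begin{itemize}
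\item We write $x=(y,z)\in\R^m\times\R$, and $e_z$ is the last coordinate vector. We set $\cR u=x\cdot\na u+\beta u$ and $\cT u=y\cdot\na_yu+\beta u$.
\item The norm and inner product of $L^2(\Sp)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$, and $H=H^1(\Sp)$.
\item $D_\rho(\theta)$ is a geodesic ball in $\Sp$, so that $D_4(\theta)=\Sp$. A box is a set $Q_\rho(s,\theta)=(s-\rho,s+\rho)\times D_\rho(\theta)$.
\item Rescaling $u$ about $x$ by $r$ means passing to $r^\beta u(x+r\,\cdot)$. We pass to subsequences without comment.
\item We have $\beta\geq2$ and $\frac12-\frac1{p+1}=\frac1m$. Since $p\leq2$,
\begin{equation}\label{holder}
|f'(t)-f'(t')|\leq p|t-t'|^{p-1}\quad\text{for all }t,t'\in\R.
\end{equation}
\end{itemize}

\section{Preliminaries}\label{secpre}

\subsection{Monotonicity formula and partial regularity}
The following facts go back to \cite{Pac93}; see also \cite{WW15} and \cite[\S2.1]{FWZ24}.

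\begin{prop}\label{known}
Let $u$ be a stationary solution.
\begin{enumerate}
\item The density $\Theta_r(u,x)=\frac1r\int_{B_r(x)}e(u)+\frac{\beta}{2r^2}\int_{\pa B_r(x)}u^2$ is nondecreasing in $r$. For $x=0$ its derivative is $r^{-3}\int_{\pa B_r}|\cR u|^2$.
\item For balls in a fixed compact set,
\begin{equation}\label{morrey}
\int_{B_r(x)}(|\na u|^2+|u|^{p+1})\leq\Lambda r,
\end{equation}
where $\Lambda$ is controlled by the $H^1\cap L^{p+1}$ norm of $u$ on a neighborhood of that set.
\item For each $\delta>0$ there is $\va>0$ such that $\int_{B_{2r}(x)}(|\na u|^2+|u|^{p+1})\leq\va r$ implies $r^\beta|u|\leq\delta$ in $B_r(x)$.
\end{enumerate}
\end{prop}

We call a stationary solution \emph{$\Lambda$-bounded} if \eqref{morrey} holds for all balls in its domain. Then $\int_{B_r}u^2\leq Cr^3$ and $|\Theta_r|\leq C$, by the H\"older and trace inequalities. Testing the equation with $\vp u$ gives
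\begin{equation}\label{outer}
\int\vp\,e(u)=\frac1m\int\vp|\na u|^2+\frac1{2(p+1)}\int u^2\Delta\vp.
\end{equation}

Let $u_i$ converge to a limit pair $(u,\nu)$. Then $u$ solves \eqref{eq}, and $e(u_i)\wc e(u)+\nu$ by \eqref{outer}. Hence
$$
\Theta_r(u_i,x_i)\to\Theta_r(u,\nu,x):=\Theta_r(u,x)+r^{-1}\nu(B_r(x))
$$
if $x_i\to x$ and $\nu(\pa B_r(x))=0$. The convergence is in $C^2_{\loc}$ on any open set where $u$ is bounded and $\nu=0$. If $\pa_zu_i\to0$ in $L^2_{\loc}$, then \eqref{sta} with $Y=\vp e_z$ shows that the pair is independent of $z$.

We shall subtract regular functions from a stationary solution $u$. Let $g\in W^{2,2n}_{\loc}$ and $v=u-g$. Then $-\Delta v=f(v)+h$ with $h=\Delta g+f(u)-f(v)\in L^2_{\loc}$, and
\begin{equation}\label{stav}
\dv\big(e(v)I-\na v\otimes\na v\big)=h\na v.
\end{equation}
This follows from \eqref{sta}, the equation tested with $Y\cdot\na g$, and the chain rule for $F(u)-F(u-g)\in W^{1,1}_{\loc}$. Test \eqref{stav} with $\vp\,(y,0)$ and the equation with $\beta\vp v$. Since $p$ is critical in dimension $m$, we obtain the transversal Pohozaev identity
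\begin{equation}\label{poh}
\int\vp\,v_z^2=\int\Big[(\na\vp\cdot\na v-\vp h)\,\cT v-e(v)\,y\cdot\na_y\vp\Big]
\end{equation}
for Lipschitz $\vp$ with compact support.

\subsection{Cylindrical variables and cones}
The cylindrical form of $u$ is $w(s,\theta)=e^{-\beta s}u(e^{-s}\theta)$, and we refer to $s$ as time. We call $w$ $\Lambda$-bounded on $(s_0,\infty)$ if $u$ is $\Lambda$-bounded in $B_{e^{-s_0}}$. We have $w_s=-|x|^\beta\cR u$ and
\begin{equation}\label{cyl}
\cL w:=-w_{ss}+w_s-\Delta_\theta w+c_0w=f(w).
\end{equation}
The identities \eqref{sta} with $Y=\vp x$ and \eqref{outer} justify multiplying \eqref{cyl} by $w_s$. The result is
\begin{equation}\label{cons}
\pa_s\fe(w)=\dv_\theta(w_s\na_\theta w)-w_s^2,\qquad \fe(w):=\tfrac12(|\na_\theta w|^2+c_0w^2-w_s^2)-F(w).
\end{equation}
Put $K=\|w_s\|^2$ and $E(s)=\Theta_{e^{-s}}(u,0)$. Differentiating $r\Theta_r$ and using Proposition \ref{known}(1), we find, for a.e.\ $s$,
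\begin{equation}\label{EK}
E=J(w)-\tfrac12K,\qquad E'=-K.
\end{equation}

\begin{lem}\label{cone}
Let $\Lambda$-bounded solutions $u_i$ converge to $(u,\nu)$ in a ball about $0$. Suppose that $\cR u_i\to0$ in $L^2_{\loc}$ on an annulus about $0$.
\begin{enumerate}
\item On the annulus, $u=|x|^{-\beta}U(x/|x|)$ with $U\in C^2(\Sp)$ and $J'(U)=0$, and $\nu=dr\otimes\nu'$ in polar coordinates. The measure
$$
\fm=\tfrac1m(|\na U|^2+c_0U^2)\,d\theta+\nu'
$$
has total mass $\lim_iE_i$ and satisfies $\int\theta\,d\fm=0$.
\item If the limit is taken in $\R^n$, and $\cR u_i\to0$ and $\pa_zu_i\to0$ in $L^2_{\loc}(\R^n)$, then $u=0$ and $\nu$ is a constant multiple of $\HH^1\llcorner\{y=0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
The limit of $w_i$ is a function $U\in H$ with $J'(U)=0$, and it is $C^2$ by \cite{Tru68}. Passing to the limit in \eqref{cons} and \eqref{EK} gives the form of $\nu$ and the total mass, since $J(U)=\frac1m\|U\|_H^2$.

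Let $\xi\in\R^n$ and $l=\xi\cdot\theta$. Use $Y=\psi(|x|)\xi$ in \eqref{sta}, with $\psi'$ supported in the annulus. The radial derivatives converge strongly, so
$$
\int l\,d\nu'+\int_{\Sp}\Big[l\Big(\frac12|\na U|^2-\frac{\beta^2}2U^2-F(U)\Big)+\beta U\na l\cdot\na U\Big]=0.
$$
Since $\Delta l=-ml$, we have $\int U\na l\cdot\na U=\frac m2\int lU^2$ and $\int l|U|^{p+1}=\int l(|\na U|^2+(c_0+\frac m2)U^2)$. Substitution gives $\int l\,d\fm=0$.

In (2), $u$ is independent of $z$ and tends to zero at infinity, so $u=0$. Also $\nu=\nu''\otimes dz$, where $\nu''$ is locally finite and invariant under dilations. Hence $\nu''$ is supported at $0$.
\end{proof}

\subsection{Bubbles}
Put $\lambda_a=1-|a|^2$, and give the parameter ball the hyperbolic metric $|da|/\lambda_a$. A sum $\sigma=\sum_{j=1}^kU_{a_j}$, $k\geq0$, is \emph{$\delta$-separated} if the mutual distances of the $a_j$ are at least $1/\delta$. Direct computation gives
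\begin{equation}\label{sizes}
|\pa_a^jU_a|\leq C_j\lambda_a^{-j}U_a,\quad\|U_a\|\leq C\lambda_a,\quad\|U_a\|_{L^1}\leq C\lambda_a^2,\quad\|\xi\cdot\pa_aU_a\|\asymp|\xi|.
\end{equation}
As the distance between $a$ and $b$ tends to infinity, $\langle U_a,U_b\rangle=o(\lambda_a\lambda_b)$ and $q_{ab}:=\int U_a^pU_b\to0$. Moreover, by \cite[Appendix B]{FG20},
\begin{equation}\label{inter}
\int(U_aU_b)^{\frac{p+1}2}\leq Cq_{ab}^{\frac{p+1}2}|\log q_{ab}|.
\end{equation}
The form $J''(U_a)$ is nonnegative on $\{\phi:\int U_a^p\phi=0\}$, and vanishes there only on the span of $\pa_aU_a$ \cite{BE91}. By \cite{Tru68,CGS89}, the nonzero nonnegative finite energy solutions of \eqref{eq} in $\R^m$ are the stereographic images of the $U_a$. We call them bubbles too. They satisfy $\int_{\R^m}e(v)=J_0$.

A \emph{frame} is a sequence of balls $D_{\rho_i}(\theta_i)$ with either $\rho_i\to0$ or $\rho_i\equiv4$; the latter is the top frame. To view functions $\phi_i$ in a frame of the first kind is to pass to $\rho_i^\beta\phi_i(\exp_{\theta_i}(\rho_iy))$. In the top frame nothing is rescaled. Two frames are equivalent if the balls of each lie in a fixed multiple of the balls of the other. A sequence $U_{a_i}$ converges to a bubble in one frame, up to equivalence, and to zero in $L^2_{\loc}$ in all others.

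We measure errors in the scale invariant norm
$$
\|\phi\|_*=\sup_{\theta,\ \rho\leq4}\rho^{-1}\|\phi\|_{L^2(D_\rho(\theta))}.
$$
For every $\rho>0$ we have $|\phi|\leq C\rho\,\mathcal M(|\na\phi|+|\phi|)+C\rho^{-\beta}\|\phi\|_*$, where $\mathcal M$ is the maximal operator. Optimizing in $\rho$ as in \cite{Hed72} gives
\begin{equation}\label{refined}
\int_{\Sp}|\phi|^{p+1}\leq C\|\phi\|_*^{p-1}\|\phi\|_H^2.
\end{equation}

\section{Good and bad times}\label{sectimes}

\begin{defn}
A time $s$ is \emph{$\va$-good} for $w$ if $\int_{Q_\rho(s,\theta)}w_s^2\leq\va\rho$ for all $\theta\in\Sp$ and $0<\rho\leq4$. The other times are \emph{$\va$-bad}. They form an open set.
\end{defn}

Small boxes are almost Euclidean, in the following sense. Rescale a $\Lambda$-bounded solution about $e^{-s}\theta$ by $e^{-s}\rho$, and let the $z$-axis point in the direction $\theta$. On any fixed ball, the rescaled cylindrical coordinates are $O(\rho)$-close in $C^1$ to $(y,-z)$. By \eqref{morrey}, the rescaled $-w_s$ differs from $u_z$ by $O(\rho)$ in $L^2$.

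\subsection{Bubble decomposition at good times}
The next lemma is in the spirit of \cite{Str84}. It needs no bound for $\|w(s)\|_H$ or $J'(w(s))$, because the number of bubbles is controlled by the monotonicity formula.

\begin{lem}\label{decomp}
Given $\Lambda,\Theta$ and $\delta\in(0,1)$, there are $\va,C_\delta>0$ with the following property. Let $w\geq0$ be $\Lambda$-bounded on $(s-6,\infty)$. If $s$ is $\va$-good and $E(s)\leq\Theta+\va$, then:
\begin{enumerate}
\item $\|w(s)-\sigma\|_*\leq\delta$ for a $\delta$-separated sum $\sigma$ of $k$ bubbles, where $kJ_0\leq\Theta$;
\item for all $0<\rho\leq1$, with $C=C(n)$,
$$
\int_s^{s+\rho}\Big(\int_{\Sp}w^{p+1}-C\delta^{p-1}\|w\|_H^2\Big)_+ds'\leq C_\delta\rho.
$$
\end{enumerate}
\end{lem}

\begin{proof}
Take $s=0$, and consider a sequence $w_i$ satisfying the hypotheses with $\va_i\to0$.

\emph{Step 1. Limits in frames.} In a frame with $\rho_i\to0$, the rescaled solutions converge to a pair $(v(y),\nu'\otimes dz)$. By \eqref{morrey}, $v$ has finite energy and $\nu'$ is finite. Thus $v$ is zero or a bubble. The traces $w_i(0)$, viewed in the frame, converge to $v$ in $L^2_{\loc}$. Define the \emph{mass} of the frame to be the energy of $v$, which is $0$ or $J_0$, plus the total mass of $\nu'$. Lemma \ref{cone} gives the same description of the top frame, whose mass is at most $\Theta$.

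Suppose that a frame $\mathfrak g=(D_{\rho_i'}(\theta_i'))$ shrinks to a point $y_0$ when viewed in a frame $\mathfrak f$ with radii $\rho_i$. For fixed $R$, small $r$ and large $i$,
$$
\Theta_{R\rho_i'}(u_i,\theta_i')\leq\Theta_{r\rho_i}(u_i,\theta_i').
$$
Let $i\to\infty$, and then $R\to\infty$ and $r\to0$. After division by $2$ we get
\begin{equation}\label{nested}
\operatorname{mass}(\mathfrak g)\leq\nu'_{\mathfrak f}(\{y_0\}).
\end{equation}

\emph{Step 2. Counting.} Let $\mathcal F$ be a finite family of pairwise inequivalent frames. The weight of a member is its mass if no other member shrinks to a point in it, and is the energy of its limit $v$ otherwise. We claim that the total weight is at most $\Theta$.

Let $\mathfrak f$ be the frame of smallest balls containing all members, or the top frame if these balls do not shrink. By \eqref{nested}, it suffices to bound the total weight by $\operatorname{mass}(\mathfrak f)$. We use induction on $\#\mathcal F$, the case of one member being clear. At most one member is equivalent to $\mathfrak f$. Group the others according to the point to which they shrink in $\mathfrak f$. By the minimality of $\mathfrak f$, each group is a proper subfamily. By induction and \eqref{nested}, its weight is at most the corresponding atom of $\nu'_{\mathfrak f}$. Adding these bounds proves the claim.

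\emph{Step 3. Proof of} (1). Suppose that $k$ inequivalent frames with nonzero limits $v$ have been found, and let $\sigma_i$ be the sum of the corresponding bubbles. If $\|w_i(0)-\sigma_i\|_*\not\to0$, there is a frame in which $w_i(0)-\sigma_i$ has a nonzero limit. It is inequivalent to the previous frames, and its $v$ is nonzero. By Step 2 this process stops, with $kJ_0\leq\Theta$. Hence (1) holds for small $\va$.

\emph{Step 4. Proof of} (2). We claim that there is $L$ such that, for small $\va$ and all $\rho\leq1$, we have $w\leq\delta\rho^{-\beta}$ on $(0,\rho)\times(\Sp\setminus Z)$, where $Z$ is a union of at most $L$ balls of radius $L\rho$. Otherwise some sequence $w_i$ has arbitrarily many frames with a common radius $\rho_i$, at mutual distances much larger than $\rho_i$, in which the rescaled solutions do not tend to zero locally uniformly. By Proposition \ref{known}(3), each has mass at least $c(n)>0$. This contradicts Step 2.

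By \eqref{morrey}, the integral of $w^{p+1}$ over $(0,\rho)\times Z$ is at most $C_\delta\rho$. Outside $Z$ we have $w(s')\leq\sigma+\psi$, where
$$
\psi=\big(\min\{w(s'),\delta\rho^{-\beta}\}-\sigma\big)_+.
$$
For $r\geq\rho$, goodness gives $\|w(s')-w(0)\|_{L^2(D_r)}\leq\sqrt\va\,r$. For $r<\rho$ we use $\psi\leq\delta\rho^{-\beta}$. Thus $\|\psi\|_*\leq C\delta$ if $\va\leq\delta^2$. Since $\|\psi\|_H\leq\|w(s')\|_H+\|\sigma\|_H$, assertion (2) follows from \eqref{refined}.
\end{proof}

\subsection{The measure of the bad times}
No sign condition is needed in this subsection.

\begin{prop}\label{bad}
Given $\Lambda,\va,\kappa>0$, there is $\va_*>0$ with the following property. Let $0<\ell\leq1$, let $w$ be $\Lambda$-bounded on $(s-10,\infty)$, and assume that
\begin{equation}\label{smallK}
\int_{s-\rho}^{s+\rho}K\leq\va_*\rho\quad\text{for }\ell\leq\rho\leq6.
\end{equation}
Then the set of $\va$-bad times in $(s-2\ell,s+2\ell)$ has measure at most
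$$
\kappa\int_{s-3\ell}^{s+3\ell}\int_{\{|w_s|\geq2\}}w_s^2.
$$
\end{prop}

The proof rests on the next lemma. It says that, if $u$ is close to a line over a long range of scales, then $u_z^2$ cannot concentrate on a small set of slices.

\begin{lem}\label{spread}
Given $\Lambda\geq4$, there are $N,c,t_*>0$ with the following property. Let $0<t\leq t_*$ and let $u$ be $\Lambda$-bounded in $B_{20/\sqrt t}$. Assume that
\begin{gather}
\int_{B_1}u_z^2\geq\frac t\Lambda,\qquad\int_{B_r}u_z^2\leq\Lambda tr\quad\text{for }1\leq r\leq20/\sqrt t,\label{hypa}\\
|y|^\beta|u|\leq1\quad\text{for }\sqrt t/2\leq|y|\leq2/\sqrt t,\ |z|\leq8|y|.\label{hypb}
\end{gather}
Let $\hat z\in C^1(B_N)$ satisfy $\hat z(0)=0$ and $|\na\hat z-e_z|\leq t^2$. Then
$$
\int_{B_N\cap\{\hat z\notin T\}}u_z^2\geq ct\quad\text{for every Borel set }T\subset\R\text{ with }|T|\leq c.
$$
\end{lem}

\begin{proof}
Let $|T|\leq\frac14$ and put $S=(\int_{B_N\cap\{\hat z\notin T\}}u_z^2)^{1/2}+\sqrt{|T|t}$. It suffices to show that $S\geq c\sqrt t$. Note that $\int_{B_N}|u_z|\leq C_NS$. Constants without the subscript $N$ do not depend on $N$.

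\emph{Step 1. Estimates away from the axis.} For $\sqrt t\leq r\leq1/\sqrt t$ let
$$
\omega(r)=\sup_{|y|=r,\ |z|\leq5r}\big(r^{\beta+1}|u_z|+r^{\beta+2}|u_{zz}|\big).
$$
By \eqref{hypb}, interior estimates apply to $-\Delta u_z=f'(u)u_z$. They give $\omega(r)\leq C\sqrt t(1+r^{-1/2})$, and also $\omega(r)\leq C_NS$ for $6/N\leq r\leq N/6$. Set
$$
W(r)=t^{3/4}(r^{3/2}+r^{-3/2})+\int_{\sqrt t}^{1/\sqrt t}\min\Big\{\frac r\rho,\frac\rho r\Big\}^{3/2}\omega(\rho)\frac{d\rho}\rho.
$$
Then $-(r\pa_r)^2W+\frac94W=3\omega$, and $W\geq1$ at both ends of the range. Since $\beta^2-1>\frac94$, the positive function $|y|^{-\beta}W(|y|)$ is a strict supersolution for the equation $-\Delta_yu-|u|^{p-1}u=u_{zz}$ on $\{z=0\}$, regarded as linear in $u$. The same holds for $-u$. Hence $|y|^\beta|u(y,0)|\leq W(|y|)$. Integrate in $z$ and apply interior estimates once more. For $|y|=r$ and $|z|\leq4r$ we obtain
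\begin{equation}\label{lateral}
r^\beta|u|+r^{\beta+1}|\na u|\leq
\begin{cases}
C(t^{1/2}r^{-1/2}+t^{3/4}r^{-3/2})&\text{if }2\sqrt t\leq r\leq4,\\
C(t^{3/4}+N^{-1}t^{1/2})+C_NS&\text{if }1\leq r\leq2.
\end{cases}
\end{equation}

\emph{Step 2. A height bound.} We show that
\begin{equation}\label{height}
\int_{\{|y|<2,\ |z|<2\}}|\cT u|^2\leq Ct.
\end{equation}
Use \eqref{morrey} for $|y|\leq2\sqrt t$ and \eqref{lateral} elsewhere to get
\begin{equation}\label{slab}
t^{-1/2}\int_{\{|y|<4,\ |z|<4\sqrt t\}}\big(u^2+|y|^2|\na u|^2+|y|^2|u|^{p+1}\big)\leq Ct.
\end{equation}
Integration in $z$ and \eqref{hypa} then give $\int_{\{|y|,|z|<4\}}u^2\leq Ct$.

Let $\zeta$ be a smooth even cutoff, nonincreasing on $[0,\infty)$, equal to $1$ on $[0,2]$ and to $0$ on $[4,\infty)$. Let $\psi$ be the odd function with $\psi'=\zeta^2(z)-t^{-1/2}\zeta^2(t^{-1/2}z)$. It has compact support and $|\psi|\leq C\zeta^2$. Put $G=|y|^2\zeta^2(|y|)$ and $\vp=G\zeta^2(z)$. Taking $Y=\psi Ge_z$ in \eqref{sta} gives
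$$
\int\psi'G\,(e(u)-u_z^2)=\int\psi\,u_z\na G\cdot\na u.
$$
By \eqref{slab} and \eqref{hypa}, it follows that $\int\vp\,e(u)\leq Ct+C\sqrt t\,(\int\vp|\na u|^2)^{1/2}$. Now \eqref{outer} yields $\int\vp|\na u|^2\leq Ct$, which proves \eqref{height}.

\emph{Step 3. Conclusion.} Choose a Lipschitz function $\chi\geq0$, equal to $1$ on $[-\frac54,\frac54]$ and to $0$ outside $[-\frac74,\frac74]$, with $|\chi'|\leq4$ and $\chi'=0$ a.e.\ on $T$. Apply \eqref{poh} to $u$ with the test function $\chi(\hat z)\zeta(2|y|)$. By \eqref{height}, the terms containing $\chi'$ contribute at most $CS\sqrt t+Ct^2$. The other terms on the right are supported in $1\leq|y|\leq2$, where \eqref{lateral} applies. Therefore
$$
t/\Lambda\leq CS\sqrt t+C(t^{3/2}+N^{-2}t)+C_NS^2.
$$
Choose $N$ large and then $t_*$ small. This gives $S\geq c\sqrt t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bad}]
Let $\mu=w_s^2\,ds\,d\theta$, and let $\mu'$ be its restriction to $\{|w_s|\geq2\}$. By Vitali's lemma there are boxes $Q_{\rho_k}(X_k)$, centered at times in $(s-2\ell,s+2\ell)$ and with disjoint time intervals, such that $\mu(Q_{\rho_k}(X_k))>\va\rho_k$ and the measure to be estimated is at most $10\sum_k\rho_k$.

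Fix $t_0<\va$, small in terms of $\Lambda$, and put $t_j=t_0^{4^j}$ for $0\leq j\leq j_0$. The integer $j_0$ is chosen at the end, and $\va_*$ is taken small in terms of $t_{j_0}$. Let $R_{k,j}\geq\rho_k$ be the largest $R\leq4$ with $\mu(Q_R(X_k))\geq t_jR$. By \eqref{smallK}, $\mu(Q_R(X_k))\leq3\va_*\max\{R,\ell\}$. Hence $R_{k,j}\leq3\va_*\ell/t_j$, and
\begin{equation}\label{stop}
\mu(Q_R(X_k))\leq t_jR\quad\text{for }R_{k,j}\leq R\leq4,\quad\text{with equality at }R=R_{k,j}.
\end{equation}

\emph{Step 1.} There are $N,c,L$, depending only on $n$ and $\Lambda$, such that the following holds for each $k$ and all but $L$ values of $j$. With $R=R_{k,j}$,
\begin{equation}\label{useful}
\mu'\big(Q_{NR}(X_k)\setminus(T\times\Sp)\big)\geq ct_jR\quad\text{whenever }|T|\leq cR.
\end{equation}
To see this, translate time so that $X_k$ corresponds to a unit vector. Rescale $u$ about this point by $2R$, with the $z$-axis in the radial direction, and let $\hat z$ be minus the rescaled time. Since $R$ is as small as we wish in terms of $t=t_j$, the function $\hat z$ is admissible in Lemma \ref{spread}, and \eqref{stop} implies \eqref{hypa}. Also $\mu-\mu'$ has mass $O(R^n)$ on $Q_{NR}$. So \eqref{useful} follows from the lemma, after enlarging $N$, whenever \eqref{hypb} holds.

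By compactness, Lemma \ref{cone}(2) and Proposition \ref{known}(3), there is $M=M(n,\Lambda)$ such that $|y|^\beta|u|\leq1$ for $r\leq|y|\leq2r$ and $|z|\leq8|y|$, provided that
$$
r^{-1}\int_{B_{Mr}}u_z^2\leq\frac1M\quad\text{and}\quad r^{-3}\int_{B_{Mr}}|\cR u|^2\leq\frac1M.
$$
For $\sqrt t/4\leq r\leq2/\sqrt t$, the first quantity is at most $CM\sqrt t\leq1/M$ by \eqref{stop}. The second quantity is scale invariant, and its sum over dyadic radii is bounded by the monotonicity formula centered at $X_k$. Thus the second condition fails for at most $L$ dyadic radii. Before rescaling, the relevant range of radii is $[\frac12R_{k,j}t_j^{1/2},4R_{k,j}t_j^{-1/2}]$. These ranges are disjoint, because $t_{j+1}R_{k,j+1}\geq t_jR_{k,j}$ and $t_{j+1}=t_j^4$. This proves the claim.

\emph{Step 2.} The sets $W_j=\bigcup_kQ_{NR_{k,j}}(X_k)$ increase with $j$ and lie over $(s-3\ell,s+3\ell)$. Let $j\geq1$, and suppose that \eqref{useful} holds for $(k,j)$. Consider a box $Q_{NR'}(X_{k'})$, with $R'=R_{k',j-1}$, that meets $Q_{NR}(X_k)$. By \eqref{stop}, $t_{j-1}R'\leq3Nt_j\max\{R,R'\}$, so $R'<R$. All such boxes therefore lie in $Q_{3NR}(X_k)$. By Vitali's lemma and \eqref{stop}, the union $T$ of their time intervals has measure at most $30N^2Rt_j/t_{j-1}\leq cR$. Consequently
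$$
\mu(Q_{5NR}(X_k))\leq5Nt_jR\leq C\mu'\big(Q_{NR}(X_k)\setminus W_{j-1}\big).
$$
Apply Vitali's lemma to the boxes $Q_{NR_{k,j}}(X_k)$ for which \eqref{useful} holds. Since the boxes $Q_{\rho_k}(X_k)$ are disjoint, the sum of $\va\rho_k$ over these $k$ is at most $C\mu'(W_j\setminus W_{j-1})$. Summing over $j$ gives
$$
(j_0-L)\,\va\sum_k\rho_k\leq C\mu'(W_{j_0}).
$$
It remains to choose $j_0$ large.
\end{proof}

\section{A one-sided {\L}ojasiewicz inequality}\label{secloj}

\subsection{A multiplier near sums of bubbles}
Let $\mathbf d(w,w')$ be the supremum of $\langle w-w',\psi\rangle$ over all $\psi$ that are supported in some ball $D_\rho$, $\rho\leq4$, and satisfy $|\na^j\psi|\leq\rho^{-m/2-j}$ for $j=0,1,2$. Clearly $\mathbf d(w,w')\leq C\|w-w'\|$.

\begin{lem}\label{mult}
Given $k_0\geq1$, there are $\delta_0,\gamma,c\in(0,1)$ and $C$ with the following property. Let $\cN$ be the set of $w\in L^2(\Sp)$ within $\|\cdot\|_*$-distance $\delta_0$ of a $\delta_0$-separated sum of $k\leq k_0$ bubbles. There is a map $\Sigma:\cN\to H$ such that, with $\Phi(w)=(1+\gamma)w-\Sigma(w)$, the following hold.
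\begin{enumerate}
\item $\|\Sigma(w)\|_H\leq C$ and $\|\Sigma(w)-\Sigma(w')\|\leq C\mathbf d(w,w')$.
\item If $w\in\cN\cap H$, then
$$
\langle J'(w),\Phi(w)\rangle\geq2(J(w)-kJ_0)+c\|\Phi(w)\|_H^2.
$$
Moreover $\|w-\sigma\|_H\leq C\|\Phi(w)\|_H$ for a sum $\sigma$ of $k$ bubbles whose parameters are within distance $1$ of the given ones.
\item Let $w(s)$ and $\Phi(s)$ be $H^1$ curves in $L^2(\Sp)$. If $w(s)\in\cN$ and $\Phi(s)=\Phi(w(s))$ for $s$ in a closed set $G$, then $\langle w_s,\Phi_s\rangle\geq-\frac12\|w_s\|^2$ a.e.\ on $G$.
\item If $U$ is zero or a bubble and $U+v\in\cN$, then
$$
\|\Sigma(U+v)-(1+\gamma)U\|_{L^1}\leq C_U(\|v\|_{L^1}+\|v\|^2).
$$
\end{enumerate}
\end{lem}

\begin{proof}
We choose constants in the order $R,A,\gamma,\delta_0$. The symbol $o(1)$ refers to $\delta_0\to0$. Constants may depend on $R$ unless stated otherwise, but not on $\delta_0$.

Let $\chi_a(\theta)=\chi(|\theta-a|/(R\lambda_a))$, where $\chi$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $Z_a=\chi_a\pa_aU_a$. Then
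\begin{equation}\label{tail}
\|Z_a-\pa_aU_a\|\leq C(n)/R.
\end{equation}
By \eqref{sizes}, the matrices $M_a=\int Z_a\otimes\pa_aU_a$ are uniformly positive definite for large $R$.

\emph{Step 1. Modulation.} Let $a_j^0$ be the given parameters and $\lambda_j=\lambda_{a_j^0}$. Write $a_j=a_j^0+\lambda_j\xi_j$ with $|\xi_j|\leq\sqrt{\delta_0}$, and set $U_j=U_{a_j}$, $\sigma=\sum U_j$ and $\phi=w-\sigma$. The map $\xi\mapsto(\lambda_j^{-1}\langle\phi,Z_{a_j}\rangle)_j$ is $O(\delta_0)$ at $\xi=0$. Its derivative is $-\operatorname{diag}(M_{a_j^0})+o(1)$, because in the frame of one bubble the others tend to zero. By the contraction principle we can arrange that
\begin{equation}\label{orth}
\langle\phi,Z_{a_j}\rangle=0\quad\text{for all }j,\qquad\|\phi\|_*\leq C\delta_0.
\end{equation}
Put $\tau_j=\int U_j^p\phi$. Then $|\tau_j|\leq C\min\{\|\phi\|_*,\|\phi\|_{L^{p+1}}\}$. Define
$$
\Psi=\phi-A\sum_j\tau_jU_j,\qquad\Phi=\phi+\gamma\Psi,\qquad\Sigma=(1+\gamma)\sigma+\gamma A\sum_j\tau_jU_j.
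$$
For small $\gamma$ we have $\|\Phi\|_H\asymp\|\phi\|_H$, and $\Sigma$ is bounded in $H$.

\emph{Step 2. Proof of} (1) \emph{and} (4). Let $w=\sigma+\phi$ and $w'=\sigma'+\phi'$ be two such decompositions, and let $d=\mathbf d(w,w')$. Fix a small $\va>0$, and pair a parameter of $\sigma$ with a parameter of $\sigma'$ if their hyperbolic distance is at most $\va$.

Every unpaired parameter satisfies $\lambda_a\leq Cd$. Otherwise there is a sequence with $\delta_0\to0$ and $d/\lambda_a\to0$. In the frame of $a$, the functions $w$ and $w'$ then have the same distributional limit, which is a bubble. So $a$ has a partner.

Subtract the conditions \eqref{orth} for a pair $a_i,a_i'$:
\begin{equation}\label{subtract}
\langle\sigma-\sigma',Z_{a_i}\rangle=\langle w-w',Z_{a_i}\rangle+\langle\phi',Z_{a_i}-Z_{a_i'}\rangle.
\end{equation}
The right side is $O(d)+o(1)|a_i-a_i'|$. On the left, the pair $i$ contributes $(M_{a_i}+O(\va))(a_i-a_i')$. Another pair $j$ contributes $o(1)|a_j-a_j'|$, and the unpaired bubbles contribute $O(d)$. Hence $\sum|a_i-a_i'|\leq Cd$ and $\|\sigma-\sigma'\|\leq Cd$. Taking $w=w'$ shows that the decomposition is unique.

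A dyadic partition writes $\lambda_aU_a^p$ as a combination, with summable coefficients, of test functions admissible for $\mathbf d$. Therefore $\lambda_{a_i}|\tau_i-\tau_i'|\leq Cd$ for each pair, and (1) follows.

For (4), take $w=U+v$ and $w'=U$. The unpaired bubbles have $L^1$ norm at most $C\|v\|^2$, by \eqref{sizes}. There is at most one pair. For it, $Z_{a_i}$ and $U_i^p$ are bounded in terms of $U$, and \eqref{subtract} gives $|a_i-a_i'|\leq C_U(\|v\|_{L^1}+\|v\|^2)$. The same bound follows for $\|\phi\|_{L^1}$ and $|\tau_i|$. This proves (4).

\emph{Step 3. Proof of} (3). By Step 2, $\sigma$ and $\Psi$ are Lipschitz functions of $w\in L^2$. They are therefore differentiable along $G$ at almost every $s\in G$, and $\|\Psi_s\|\leq C(1+A)\|w_s\|$. Let $s'\to s$ in $G$. Along a subsequence, the difference quotients of the parameters $a_j(s)$ converge to vectors $\dot a_j$. Any further bubbles at time $s'$ have scale $O(|s'-s|)$, so their difference quotients tend weakly to zero. Hence $\sigma_s=\sum_j\dot a_j\cdot\pa_aU_j$. These terms are almost orthogonal, so $|\dot a_j|\leq C(n)\|\sigma_s\|$.

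Differentiating \eqref{orth} gives $\langle\phi_s,Z_{a_j}\rangle=o(1)|\dot a_j|$. With \eqref{tail}, we obtain
$$
|\langle\phi_s,\sigma_s\rangle|\leq o(1)\|\sigma_s\|^2+C(n,k_0)R^{-1}\|\phi_s\|\|\sigma_s\|.
$$
Since $w_s=\sigma_s+\phi_s$, a large $R$ ensures that $\langle w_s,\phi_s\rangle\geq-\frac14\|w_s\|^2$. Assertion (3) follows if $\gamma$ is small in terms of $R$ and $A$.

\emph{Step 4. Coercivity.} Let $L=J''(\sigma)$. There are $A$ and $c$ such that, for small $\delta_0$, every $\phi\in H$ orthogonal to the $Z_{a_j}$ satisfies
\begin{equation}\label{coerc}
\langle L\phi,\phi\rangle+(p-1)A\sum_j\tau_j^2\geq c\|\phi\|_H^2.
\end{equation}
Otherwise there is a sequence with $\delta_0\to0$, $\|\phi\|_H=1$, $\tau_j\to0$ and $\limsup\langle L\phi,\phi\rangle\leq0$. Let $\phi_j$ and $V_j$ be the weak limits of $\phi$ and $U_j$ in the frame of $U_j$. Since $\sigma^{p-1}\leq\sum U_j^{p-1}$ and $\int V_j^p\phi_j=0$,
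$$
1\leq p\sum_j\int V_j^{p-1}\phi_j^2\leq\sum_j\|\phi_j\|_H^2\leq1.
$$
In a Euclidean frame the norm here is the Dirichlet norm. Equality forces each $\phi_j$ into the kernel of the second variation, and then the orthogonality conditions give $\phi_j=0$. This is a contradiction.

Since $\langle L\phi,U_j\rangle=-(p-1)\tau_j+o(1)\|\phi\|_H$, \eqref{coerc} gives $\langle L\phi,\Psi\rangle\geq\frac c2\|\phi\|_H^2$.

\emph{Step 5. Proof of} (2). Put $q=\sum_{i\neq j}\int U_i^pU_j$. Expanding at each point about the largest of the $U_j$, we get
\begin{gather*}
\sigma^{p+1}\geq\sum_jU_j^{p+1}+(p+1)\sum_{i\neq j}U_i^pU_j-C\sum_{i\neq j}(U_iU_j)^{\frac{p+1}2},\\
0\leq\sigma^p-\sum_jU_j^p\leq C\sum_{i\neq j}(U_iU_j)^{\frac p2}.
\end{gather*}
Also $\|\sigma\|_H^2=\sum\|U_j\|_H^2+q$. By \eqref{inter},
$$
J(\sigma)\leq kJ_0-\big(\tfrac12-o(1)\big)q,\qquad\|J'(\sigma)\|_{H^{-1}}^2\leq o(1)q.
$$
By \eqref{holder} and \eqref{refined}, the Taylor remainders in the next two formulas are bounded by $C\int|\phi|^{p+1}=o(1)\|\phi\|_H^2$. Thus
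\begin{align*}
2(J(w)-kJ_0)&\leq\langle L\phi,\phi\rangle-q+o(1)(q+\|\phi\|_H^2),\\
\langle J'(w),\Phi\rangle&=\langle L\phi,\phi\rangle+\gamma\langle L\phi,\Psi\rangle+o(1)(q+\|\phi\|_H^2).
\end{align*}
Subtracting and using Step 4 proves (2).
\end{proof}

\subsection{The integrated inequality}
We now combine the multiplier with the results of \S\ref{sectimes}. Given $\Theta$, we use Lemma \ref{mult} with a fixed $k_0>|\Theta|/J_0$.

\begin{prop}\label{main}
Given $\Lambda$ and $\Theta$, there is $c>0$ such that for every $\kappa>0$ there is $\va_*>0$ with the following property. Let $I$ be a compact interval, $0<\ell\leq1$, and let $I^+$ be the $3\ell$-neighborhood of $I$. Let $w\geq0$ be $\Lambda$-bounded on $(\min I-10,\infty)$. Assume that $E\leq\Theta+\va_*$ on $I^+$ and that \eqref{smallK} holds for all $s\in I$. Let $g\in W^{2,2n}_{\loc}(I^+\times\Sp)$ satisfy $\|g\|_{C^1}\leq\va_*$, and put
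$$
\wt w=w-g,\quad h=\cL\wt w-f(\wt w),\quad\wt K=\|\wt w_s\|^2,\quad\wt E=J(\wt w)-\tfrac12\wt K.
$$
Then there is a curve $\Sigma(s)$, equal to $\Sigma(\wt w(s))$ on a closed set and affine on the complementary intervals, which have length less than $\ell$, such that $\Phi=(1+\gamma)\wt w-\Sigma$ satisfies
\begin{multline}\label{loj}
\int\eta\Big[2(\wt E-\Theta)+\frac12\wt K+c\|\Phi\|_H^2\Big]ds\\
\leq\int\Big[(|\eta'|+\eta)\wt K^{1/2}+\eta\|h\|\Big]\|\Phi\|\,ds+\kappa\int_{I^+}\eta^*\wt K\,ds
\end{multline}
for every Lipschitz $\eta\geq0$ supported in $I$. Here $\eta^*(s)=\sup_{|s'-s|\leq5\ell}\eta(s')$.
\end{prop}

\begin{proof}
Fix a small $\delta\leq\delta_0/2$ and take $\va$ from Lemma \ref{decomp}. Good and bad times refer to $w$ and this $\va$. For small $\va_*$, at each good time in $I^+$ we have $\wt w(s)\in\cN$, with $kJ_0\leq\Theta$.

Apply Proposition \ref{bad}, with a small constant $\kappa'$, at the points of an $\ell$-net of $I$. It shows that each component $I'$ of the bad set that meets $I$ has length less than $\ell$. Since $|\wt w_s|\geq\frac12|w_s|$ where $|w_s|\geq2$, it also gives
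\begin{equation}\label{sumbad}
\sum_{I'}|I'|\sup_{I'}\eta\leq C\kappa'\int_{I^+}\eta^*\wt K.
\end{equation}

The curve $w$ is Lipschitz for $\mathbf d$. Indeed, let $\psi$ be an admissible test function of scale $\rho$, and put $a(s)=\langle w(s),\psi\rangle$. By \eqref{cyl} and \eqref{morrey}, on an interval of length $\rho$ we have $\int|a''|\leq C$ and $\int|a'|\leq C\rho$. Thus $|a'|\leq C$. By Lemma \ref{mult}(1), $\Sigma(\wt w(s))$ is Lipschitz in $L^2$ on the good set. Its affine extension satisfies $\|\Sigma\|_H+\|\Sigma_s\|\leq C$.

We may therefore test the equation $J'(\wt w)=\wt w_{ss}-\wt w_s+h$ with $\eta\Phi$. Writing $\mathcal G=\langle J'(\wt w),\Phi\rangle+\langle\wt w_s,\Phi_s\rangle$, we get
\begin{equation}\label{tested}
\int\eta\,\mathcal G=-\int(\eta'+\eta)\langle\wt w_s,\Phi\rangle+\int\eta\langle h,\Phi\rangle.
\end{equation}
At almost every good time, Lemma \ref{mult}(2) and (3) give
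\begin{equation}\label{Glower}
\mathcal G\geq2(J(\wt w)-\Theta)-\tfrac12\wt K+c\|\Phi\|_H^2=2(\wt E-\Theta)+\tfrac12\wt K+c\|\Phi\|_H^2.
\end{equation}
At a bad time, the bounds for $\Sigma$ give $\langle\wt w_s,\Phi_s\rangle\geq-C$ and
$$
\langle J'(\wt w),\Phi\rangle\geq\Big(1+\frac\gamma2\Big)\|\wt w\|_H^2-C\int_{\Sp}w^{p+1}-C.
$$
Apply Lemma \ref{decomp}(2) at the left endpoint of $I'$, and choose $\delta$ so that $C\delta^{p-1}\leq\gamma/8$. Recall that $2J(\wt w)\leq\|\wt w\|_H^2$ and $\|\Phi\|_H\leq2\|\wt w\|_H+C$. After decreasing $c$, we see that \eqref{Glower} holds on $I'$ up to a nonnegative error whose integral is at most $C|I'|$. Now \eqref{loj} follows from \eqref{tested} and \eqref{sumbad}, if $\kappa'$ is small enough.
\end{proof}

\section{Proof of main theorems}\label{secmain}

\subsection{Proof of Theorem \ref{thmC}}\label{secC}
Let $x_0=0$. Let $u_i\geq0$ converge to $(u,\nu)$, and let $w_i$ and $w$ be the cylindrical forms. The $w_i$ are $\Lambda$-bounded on a common half-line, and $w_i(s)\to w(s)$ in $L^2(\Sp)$, locally uniformly in $s$. By Helly's theorem we may assume that $E_i\to E$ pointwise, where $E$ is bounded and nonincreasing. Put $\Theta=\lim_{s\to\infty}E(s)$.

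\subsubsection*{Step 1. Exponential convergence}
For large $s$, and then large $i$, Proposition \ref{main} applies to $w_i$ with $I=[s-2,s+2]$, $\ell=\kappa=1$ and $g=0$. Let $\eta$ be the square of a cutoff equal to $1$ on $[s-1,s+1]$. Young's inequality and \eqref{EK} give
\begin{equation}\label{step1}
\int\eta\Big[2(E_i-\Theta)+\frac c2\|\Phi_i\|_H^2\Big]\leq C\big(E_i(s-5)-E_i(s+5)\big).
\end{equation}
In the limit, $E(s+5)-\Theta\leq C(E(s-5)-E(s+5))$. Hence $E(s)-\Theta\leq Ce^{-\alpha s}$ for some $\alpha\in(0,1)$.

Since $\int_s^\infty\|w_s\|^2\leq E(s)-\Theta$, the function $w(s)$ converges exponentially in $L^2$ to a limit $U$. This limit is a nonnegative critical point of $J$, so it is zero or a bubble. Given any $\va>0$, we may translate time so that
\begin{equation}\label{decay}
E(s)-\Theta+\|w(s)-U\|^2\leq\va^{2n}e^{-\alpha s}\quad\text{for }s\geq-20.
\end{equation}
Below, $C$ is independent of $\va$, $\kappa$ and $j$.

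\subsubsection*{Step 2. The regular parts}
Let $A=1+\max U$ and $S=(w^p-A^p)_+$. Since $p\leq2$,
\begin{equation}\label{Squad}
S\leq C(w-b)^2\quad\text{for every function }b\leq A-\tfrac12.
\end{equation}
Let $\cL^{-1}$ be the Newtonian potential, written in cylindrical variables. Its kernel $G$ is positive. If $\varrho$ is the minimum of $1$ and the distance between $(s,\theta)$ and $(s',\theta')$, then
$$
G\leq Ce^{-\beta|s-s'|}\varrho^{1-m},\qquad|\na G|\leq Ce^{-\beta|s-s'|}\varrho^{-m}.
$$
In particular, for $q=1+\frac1m$, the $L^q(d\theta)$ norm of $G$ is at most $Ce^{-\beta|s-s'|}$. For $j\geq0$ put
$$
t_j=-2^{-j},\qquad V_j=\cL^{-1}(S\mathbf 1_{\{s>t_j\}}),\qquad b_j=w-V_j,\qquad g_j=b_j-U.
$$
Then $0\leq V_{j+1}\leq V_j$. On $\{s>t_j\}$ we have $\cL b_j=\min\{w,A\}^p$, so $b_j\in W^{2,2n}_{\loc}$ there.

By \eqref{decay} and \eqref{Squad}, $\|S(s)\|_{L^1}+\|V_0(s)\|_{L^q}\leq C\va^{2n}e^{-\alpha s}$.The function $\cL g_0=\min\{w,A\}^p-U^p$ is bounded by $C\min\{1,|w-U|\}$. Interior $W^{2,2n}$ estimates therefore give
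\begin{equation}\label{g0}
|g_0|+|\na g_0|\leq C\va e^{-\alpha s/(2n)}\quad\text{for }s\geq t_1.
\end{equation}
For each $j$, the function $g_j-g_0$ is $O(e^{-\beta s})$ in $C^1$ as $s\to\infty$. Fix $0<\tau<\alpha/(2n)$ and define
$$
\mathcal E_j=\lim_{T\to\infty}\limsup_{i\to\infty}\int_{t_{j+1}}^Te^{\tau s}\|\pa_s(w_i-b_j)\|^2\,ds,\qquad\mathcal E_{-1}=\va.
$$
These numbers are finite, and $\mathcal E_0\leq C\va^2$. We claim that, if $\va$ is small,
\begin{equation}\label{induct}
\mathcal E_j\leq\va\Gamma^{-j}\quad\text{for all }j,\qquad\Gamma:=4^m.
\end{equation}

Assume that \eqref{induct} holds up to some $j\geq0$. For $0\leq k\leq j$, the function $V_k=w-U-g_k$ tends to zero in $L^2$ as $s\to\infty$, and $\int_{t_{k+1}}^\infty e^{\tau s}\|\pa_sV_k\|^2\leq\mathcal E_k$. The Cauchy--Schwarz and Hardy inequalities give
\begin{equation}\label{hardy}
\sup_{s\geq t_{k+1}}e^{\tau s}\|V_k(s)\|^2+\int_{t_{k+1}}^\infty e^{\tau s}\|V_k\|^2\,ds\leq C\mathcal E_k.
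\end{equation}
Provided that $|g_k|\leq\frac12$ for $s\geq t_{k+1}$, we can use \eqref{Squad} with $b=b_k$ to get
\begin{equation}\label{gain}
\|S(s)\|_{L^1}+\|V_{k+1}(s)\|_{L^q}\leq C\mathcal E_ke^{-\tau s}\quad\text{for }s\geq t_{k+1}.
\end{equation}
Next, $g_{k+1}-g_k$ is the potential of $S\mathbf 1_{\{t_k<s<t_{k+1}\}}$, whose mass is at most $C\mathcal E_{k-1}$. So
\begin{equation}\label{increment}
|g_{k+1}-g_k|+|\na(g_{k+1}-g_k)|\leq C2^{mk}\mathcal E_{k-1}e^{-\beta s}\quad\text{for }s\geq t_{k+1}+2^{-k-5}.
\end{equation}
The right sides sum to at most $C\va$. Starting from \eqref{g0}, we obtain \eqref{gain} and \eqref{increment} successively for all $k\leq j$. We also obtain $\|g_{k+1}\|_{C^1}\leq C\va$ in the range of \eqref{increment}.

\subsubsection*{Step 3. The induction step}
Put $\ell=2^{-j-5}$, so that $t_{j+2}=t_{j+1}+8\ell$. Write $b=b_{j+1}$, $g=g_{j+1}$ and $V=V_{j+1}$. We apply Proposition \ref{main} to $w_i$ and $g$ on $I=[t_{j+1}+4\ell,T+1]$, where $T$ is fixed and $i$ is large.

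We first check \eqref{smallK}. For $s\in I$ and $\ell\leq\rho\leq6$, let $k\in\{0,\dots,j\}$ be the largest index with $t_{k+1}\leq s-\rho$. Then $\rho\geq2^{-k-5}$, and for large $i$, uniformly in $s$ and $\rho$,
$$
\int_{s-\rho}^{s+\rho}K_i\leq C\va\Gamma^{-k}+C\va^2\rho\leq C\va\rho.
$$
If there is no such index, then $\rho\geq\frac1{32}$, and the same bound follows from \eqref{decay}. So the proposition applies if $\va$ is small in terms of $\kappa$.

Here $\wt w_i=U+v_i$, where $v_i=w_i-b\to V$ in $L^2(\Sp)$, locally uniformly in $s$. The forcing term is
$$
h_i=\big[f(b+v_i)-f(b)\big]-\big[f(U+v_i)-f(U)\big]+\big[f(b)-f(\min\{w,A\})\big].
$$
By \eqref{holder}, $|h_i|\leq C\va^{p-1}|v_i|+C\min\{V,1\}$. Hence $\|h_i\|^2\leq\mathsf h+o(1)$ locally uniformly, where $\mathsf h=C\va^{2(p-1)}\|V\|^2+C\|V\|_{L^q}^q$. By \eqref{hardy}, \eqref{gain} and $V\leq V_j$,
\begin{equation}\label{hbound}
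\int_{t_{j+1}}^\infty e^{\tau s}\mathsf h\,ds\leq C\va^{2(p-1)}\mathcal E_j+C\mathcal E_j^q.
\end{equation}

As in \eqref{cons}, the identity \eqref{stav} gives
$$
\wt E_i'=-\wt K_i+\langle h_i,\pa_s\wt w_i\rangle\leq\|h_i\|^2.
$$
Also $\int_{T'}^{T'+1}|\wt E_i-E_i|\to0$ as $T'\to\infty$, uniformly in $i$, because $g\to0$ in $C^1$. Integrate from $s$ to a time in $(T',T'+1)$ and average over that time. Letting $i\to\infty$ and then $T'\to\infty$, we get
\begin{equation}\label{Elower}
\wt E_i(s)-\Theta\geq-\int_s^\infty\mathsf h-o(1),\quad\text{uniformly on }I.
\end{equation}

Lemma \ref{mult}(4), \eqref{hardy} and \eqref{gain} bound $\Sigma(\wt w_i)-(1+\gamma)U$ in $L^1$. The bound persists under affine interpolation. Thus
\begin{equation}\label{Phi1}
\|\Phi_i(s)\|_{L^1}\leq C\mathcal E_je^{-\tau s}+o(1),\quad\text{uniformly on }I.
\end{equation}

Let $\zeta$ increase linearly from $0$ to $1$ on $[t_{j+1}+4\ell,t_{j+2}]$, and let $\xi$ decrease linearly from $1$ to $0$ on $[T,T+1]$. Extend both by constants, and take $\eta=e^{\tau s}\zeta^{m+2}\xi$ in \eqref{loj}. Since $\|\Phi_i\|\leq C$, the term containing $\xi'$ is $O(e^{(\tau-\alpha/(2n))T})$ in the limit $i\to\infty$. The rest of the first integrand on the right of \eqref{loj} is at most
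$$
\eta\Big[\frac14\wt K_i+\|h_i\|^2+C(\ell\zeta)^{-2}\|\Phi_i\|^2\Big].
$$
By the Nash inequality on $\Sp$,
$$
C(\ell\zeta)^{-2}\|\Phi_i\|^2\leq c\|\Phi_i\|_H^2+C(\ell\zeta)^{-m-2}\|\Phi_i\|_{L^1}^2.
$$
By \eqref{increment}, the last term of \eqref{loj} is at most $C\kappa(\mathcal E_j+4^{mj}\mathcal E_{j-1}^2)+o(1)$. Insert \eqref{hbound}--\eqref{Phi1}, and let $i\to\infty$ and then $T\to\infty$. We arrive at
$$
\mathcal E_{j+1}\leq C\big(\kappa+\va^{2(p-1)}\big)\mathcal E_j+C\mathcal E_j^q+C\Gamma^j\big(\mathcal E_j^2+\mathcal E_{j-1}^2\big).
$$
Choose $\kappa$ small and then $\va$ small, independently of $j$. The right side is then at most $\va\Gamma^{-j-1}$. This proves \eqref{induct}.

\subsubsection*{Step 4. Regularity of $u$ and conicality of $\nu$}
By \eqref{induct} and \eqref{gain}, $S=0$ for $s\geq0$. That is, $w\leq A$ there. A locally bounded nonnegative solution is smooth, since it is positive or identically zero. So $u$ is smooth in a punctured ball. Linear estimates for $w-U$, together with \eqref{decay}, give $|w-U|\leq Ce^{-\alpha s/2}$. If $U=0$, then $u^{p-1}\in L^{r}$ near $0$ for some $r>n/2$, and $u$ is bounded by the linear theory. This proves (1).

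For $s>0$, the function $V_j$ is the potential of a mass that lies in $\{s\leq0\}$ and tends to zero. Hence $b_j\to w$ in $C^1_{\loc}(\{s>0\})$, and \eqref{induct} shows that
$$
\pa_sw_i\to\pa_sw\quad\text{strongly in }L^2_{\loc}(\{s>0\}).
$$
Pass to the limit in \eqref{cons} and subtract the same identity for the smooth solution $w$. The defect of $\fe(w_i)$ is therefore independent of $s$. Since $\nu(\{0\})=0$ by \eqref{morrey}, we conclude that $\nu=dr\otimes\nu'$ near $0$, for a measure $\nu'$ on $\Sp$.

\subsubsection*{Step 5. Multiplicities and balancing}
Let $s_i\to\infty$ so slowly that the translates $w_i(s_i+\cdot)$ converge to the cone $(U,\nu')$, and $E_i(s_i\pm10)\to\Theta$. Lemma \ref{cone}(1) gives (3), once $\nu'$ is identified.

By \eqref{step1} and the maximal inequality for $K_i$, we can choose $s_i'\in(s_i-1,s_i+1)$ that are $\va_i$-good with $\va_i\to0$, and at which $K_i+\|\Phi_i\|_H\to0$. By Lemma \ref{decomp}(1) and Lemma \ref{mult}(2), $w_i(s_i')$ differs by $o(1)$ in $H$ from a sum of boundedly many bubbles whose separation tends to infinity. Since $w_i(s_i')\to U$ in $L^2$, all these bubbles concentrate at points, except for one that converges to $U$ if $U\neq0$. Hence
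$$
\fe(w_i)(s_i')\wc\fe(U)+J_0\sum_kN_k\delta_{\theta_k}
$$
with positive integers $N_k$. By \eqref{cons}, for smooth $\vp(\theta)$ the essential oscillation of $\int_{\Sp}\vp\,\fe(w_i)$ on $(s_i-1,s_i+1)$ tends to zero. Choosing $s_i'$ outside a null set, we see that the same limit equals $\fe(U)+\nu'$. Thus $\nu'=J_0\sum_kN_k\delta_{\theta_k}$, and (2) and (3) follow. \qed

\subsection{Proof of Theorem \ref{thmD}}
The density $\Theta_r(x)=\Theta_r(u,\nu,x)$ of a limit pair is nondecreasing in $r$. Let $\Theta_0(x)$ be its limit as $r\to0$.

\begin{lem}\label{spindle}
Given $\Lambda$, there is $M$ with the following property. Let $(u,\nu)$ be a limit of $\Lambda$-bounded solutions in $B_{2M}$. Put $x_1=0$ and $x_2=e_z$, and assume that $\Theta_M(x_k)-\Theta_0(x_k)\leq1/M$ for $k=1,2$. Then
$$
\sing(u)\cap B_{1/4}\subset\{z\leq0,\ |y|\leq|x|/8\}.
$$
\end{lem}

\begin{proof}
Put $d(z)=\gamma_0z(1-z)$ and $\mathcal D=\{|y|<d(z)\}$. Fix $\gamma_0=\gamma_0(n)<1$ so small that $\bar u=\delta d^{-\beta}(2-|y|^2/d^2)$ satisfies $-\Delta\bar u\geq\bar u^p$ in $\mathcal D$ for all small $\delta>0$. The value of $\delta$ is fixed in Step 1. Call $\rho\in(0,\frac1{20})$ \emph{flat} if $\nu=0$ and $|y|^\beta|u|\leq\delta$ on both sets
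$$
\{\rho/2<|x-x_k|<1,\ |y|>\gamma_0|x-x_k|/8\},\quad k=1,2.
$$

\emph{Step 1. An estimate for flat radii.} Let $\rho$ be flat, and let $\mathcal S$ be the lateral boundary of $\mathcal D\cap\{\rho<z<1-\rho\}$. The barriers $\pm\bar u$ provide a solution $b$ of \eqref{eq} in this domain with $|b|\leq\bar u$ and $b=u$ on $\mathcal S$. For $2\rho\leq z\leq1-2\rho$, it satisfies scale invariant $C^2$ bounds up to $\mathcal S$.

Put $v=u_i-b$. By \eqref{holder},
$$
-\Delta v=f(v)+h,\qquad|h|\leq C\delta^{p-1}d^{-2}|v|.
$$
Since $u_i\to u$ in $C^2$ near $\mathcal S$, we may compute boundary terms as if $v=0$ on $\mathcal S$. The errors vanish as $i\to\infty$, and we suppress them.

Let $\eta(z)$ be a cutoff supported in $(2\rho,1-2\rho)$ and equal to $1$ on $(3\rho,1-3\rho)$. Put
$$
\mathcal K=\int_{\mathcal D}\eta v_z^2+\frac12\int_{\mathcal S}\eta|\na v|^2\,y\cdot\mathbf n,\qquad\mathcal I=\int_{\mathcal D}\eta\,\frac{v^2+|y|^2|\na v|^2}{d^2}.
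$$
Here $\mathbf n$ is the outer normal, and $y\cdot\mathbf n\geq d/2$. In what follows, all terms containing derivatives of $\eta$ are $O(\rho)$, by \eqref{morrey}. The identity \eqref{poh} with $\vp=\eta$, including its boundary term on $\mathcal S$, reads $\mathcal K=\int_{\mathcal D}(\eta'v_z-\eta h)\cT v$. Therefore
\begin{equation}\label{KI}
\mathcal K\leq C\delta^{p-1}\mathcal I+C\rho.
\end{equation}

For the reverse inequality let $\psi=\eta\int_{1/2}^zd^{-2}$, so that $|\psi|\leq C\eta/d$. From $\int\psi'v^2=-2\int\psi vv_z$ we get $\int\eta v^2d^{-2}\leq C(\mathcal K+\rho)$. Next, test \eqref{stav} with $\psi|y|^2e_z$. The boundary term is at most $C\mathcal K$, and so
$$
\int_{\mathcal D}\eta|y|^2d^{-2}e(v)\leq C\big(\mathcal K+\sqrt{\mathcal K\mathcal I}+\rho\big).
$$
Testing the equation with $\eta|y|^2d^{-2}v$, as in \eqref{outer}, we conclude that $\mathcal I\leq C(\mathcal K+\rho)$. We now fix $\delta$ so small that \eqref{KI} gives
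\begin{equation}\label{Crho}
\mathcal K+\mathcal I\leq C\rho.
\end{equation}

Let $P(z)$ be the integral of $e(v)-v_z^2$ over the slice of $\mathcal D$ at height $z$. By \eqref{stav}, the variation of $P$ on an interval is bounded by the corresponding parts of $\int_{\mathcal D}|hv_z|$ and $\int_{\mathcal S}|\na v|^2$. Hence
\begin{equation}\label{momentum}
\int_{L\rho}^{1/2}|P'|\,dz\leq\frac{C(\mathcal K+\mathcal I)}{L\rho}\leq\frac CL\quad\text{for }3\leq L\leq\frac1{2\rho}.
\end{equation}

\emph{Step 2. All radii are flat if $M$ is large.} Suppose that this fails for a sequence of pairs with $M\to\infty$. By a diagonal argument, the limits of these pairs and of their rescalings are limits of stationary solutions, to which Lemma \ref{cone} applies.

At unit scale, the dilation derivatives about both $x_1$ and $x_2$ tend to zero in $L^2_{\loc}$. So does their difference, which is the $z$-derivative. By Lemma \ref{cone}(2), the limit is $(0,\frac\Theta2\HH^1\llcorner\{y=0\})$, where $\Theta$ is the common limit of the densities at $x_1$ and $x_2$. Thus the smallest flat radius $\rho>0$ exists and tends to zero. By symmetry, we may assume that $\rho/2$ fails to be flat at $x_1$.

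The rescalings about $x_1$ by $\rho$ converge to a cone $(U,\nu')$, whose measure $\fm$ has mass $\Theta$. Let $L\to\infty$ so slowly that the rescalings by $L\rho$ have the same limit. By \eqref{Crho}, at the scale $L\rho$ the functions $v$, $v_z$ and $|y|\na v$ tend to zero in $L^2$ on the part of $\mathcal D$ where $L\rho<z<2L\rho$. The rescaled functions $b$ are compact in $C^1$, so the defect of $e(v)$ is the defect measure of the cone. The average of $P$ over $(L\rho,2L\rho)$ therefore tends to $\nu'(\{e_z\})$. In the same way, its average over $(\frac14,\frac12)$ tends to $\Theta/2$. By \eqref{momentum}, $\nu'(\{e_z\})=\Theta/2$.

Lemma \ref{cone}(1) gives $\int(1+\theta\cdot e_z)\,d\fm=\Theta$, and the atom at $e_z$ already contributes $\Theta$. Hence $\fm$ is supported in $\{\pm e_z\}$, and $U=0$. By Proposition \ref{known}(3), the radius $\rho/2$ is then flat at $x_1$ for large $M$. This is a contradiction.

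\emph{Step 3. Conclusion.} Let $\rho\to0$ in \eqref{Crho}. Since $|b|\leq\bar u$, we get $|u|\leq\bar u$ in $\mathcal D$. By Step 2, $u$ is also locally bounded in $B_1\cap\{|y|>\gamma_0|x|/8\}$. These two sets cover the part of $B_{1/4}$ outside the stated cone.
\end{proof}

To prove the theorem, fix a compact set $Z\subset\Omega$, with the corresponding $\Lambda$ and $M$. The set $\sing(u)\cap Z$ is the union of the sets
$$
Z_j=\{x\in\sing(u)\cap Z:\Theta_{1/j}(x)-\Theta_0(x)\leq1/M\},\quad j\text{ large}.
$$
Suppose that $x\in Z_j$ is not isolated in $Z_j$. Choose $x'\in Z_j\setminus\{x\}$ close to $x$. After a rotation and a rescaling, Lemma \ref{spindle} shows that all singular points sufficiently near $x$ lie in a narrow cone about the direction $x-x'$. Choose $x''\in Z_j\setminus\{x\}$ in this cone, and apply the lemma to $x$ and $x''$. All singular points sufficiently near $x$ then also lie in a narrow cone about the direction $x-x''$. The two cones meet only at $x$, which is a contradiction.

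Thus every point of $Z_j$ is isolated in $Z_j$, and $Z_j$ is countable. \qed

\subsection{Proof of Theorem \ref{thmA} and Corollary \ref{corB}}
A stationary solution $u$ defines the limit pair $(u,0)$. So Theorem \ref{thmA}(1) follows from Theorem \ref{thmD}.

If $u\geq0$, Theorem \ref{thmC} shows that $\sing(u)$ is locally finite. At a singular point $x_0$ the profile is a bubble $U_a$ with
$$
\int_{\Sp}(a\cdot\theta)(|\na U_a|^2+c_0U_a^2)\,d\theta=0.
$$
Suppose that $a\neq0$. At a point with $a\cdot\theta>0$, the function $|\na U_a|^2+c_0U_a^2$ is strictly larger than at the reflected point across $a^\perp$. The integral is then positive. Hence $a=0$ and $U_a=c_0^{\beta/2}$, which proves Theorem \ref{thmA}(2).

In particular, $|x-x_0|^\beta u$ lies between two positive constants near $x_0$. Interior estimates give $|D^ju|\leq C_j|x-x_0|^{-\beta-j}$, and Corollary \ref{corB} follows. \qed

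\end{document}
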